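\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\tr}{tr}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Hy{\mathbb{H}}
\def\cR{\mathcal{R}}
\def\eps{\varepsilon}
\def\bs{\backslash}

\title[Gluing locally symmetric manifolds]{Gluing locally symmetric manifolds: nonpositive curvature and residual finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We glue two copies of a thickened locally symmetric manifold of higher rank along a convex subsurface, keeping a smooth metric of nonpositive curvature. As a consequence, in every dimension $d\ge 9$ there is a closed Riemannian manifold of nonpositive sectional curvature whose fundamental group is not residually finite, and hence not linear. We also construct a closed Riemannian orbifold of nonpositive curvature that is not finitely covered by a manifold.
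\end{abstract}
\maketitle

\section{Introduction}

Gluing constructions are the main source of aspherical manifolds that behave differently from the locally symmetric ones. The price is usually the geometry. For instance, the manifolds that Nguyen Phan \cite{NP} assembles from Borel--Serre compactifications mostly carry no locally $\CAT(0)$ metric, and she asks whether certain of the remaining ones carry a smooth metric of nonpositive curvature. In this paper we glue locally symmetric manifolds in another way, which does keep such a metric, and we use it to settle a basic question about nonpositively curved manifolds.

\medskip
\textbf{Residual finiteness.} A group is \emph{residually finite} if its finite index subgroups have trivial intersection. By Malcev's theorem this holds for finitely generated linear groups, so it holds for the fundamental group of a closed locally symmetric manifold. Does it hold for every closed Riemannian manifold of nonpositive curvature?

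The answer is known to be negative under weaker hypotheses. Mess \cite{Me} used the reflection group trick to get closed aspherical manifolds whose groups are not residually finite. Wise \cite{Wi} and Burger--Mozes \cite{BM} found finite locally $\CAT(0)$ complexes with such groups, and Hu's relative hyperbolization \cite{Hu} turns these into closed locally $\CAT(0)$ manifolds. All these metrics are singular, and singular metrics cannot always be replaced by Riemannian ones \cite{DJL}. To our knowledge no Riemannian example was known.

\begin{theorem}[Failure of residual finiteness]\label{main}
For every $d\ge 9$ there is a closed smooth Riemannian $d$-manifold $M$ of nonpositive sectional curvature such that $\pi_1(M)$ is not residually finite.
\end{theorem}

Thus $M$ has a closed geodesic that lifts to every finite cover, and $\pi_1(M)$ has no faithful finite dimensional representation over any field. The curvature of $M$ is negative on a nonempty open set.

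\medskip
\textbf{Gluing along convex sets.} Here is a simple model. Let $S$ be a closed hyperbolic surface, let $C_0\subset S$ be a one-holed torus with geodesic boundary, and put $F=\pi_1(C_0)$. Joining two copies of $S$ by the strip $C_0\times[0,1]$ gives a locally $\CAT(0)$ complex. Now suppose that $S$ is totally geodesic in a locally symmetric manifold $B=\Gamma\bs X$, and join two copies of $B$ by the same strip. If $\Gamma$ has the congruence subgroup property, then finite quotients of $\Gamma$ cannot tell $F$ from a finite index subgroup of $\pi_1(S)$. By a standard argument (compare \cite{LN}), the double $\Gamma*_F\Gamma$ is then not residually finite. Doubles of superrigid lattices along free subgroups were used in a similar spirit to get nonlinear hyperbolic groups in \cite{CST}.

The problem is to thicken this singular space to a smooth one. By a \emph{convex piece} we mean a compact connected codimension $0$ submanifold of a nonpositively curved Riemannian manifold without boundary (not necessarily complete), whose boundary is smooth and has positive semidefinite second fundamental form.

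\begin{theorem}[Gluing]\label{gluing}
Let $n\ge2$ and $m\ge 3$, and let $B=\Gamma\bs(\Hy^n\times\Hy^m)$, where $\Gamma<\Isom(\Hy^n)\times\Isom(\Hy^m)$ is a torsion-free cocompact lattice. Let $S\subset B$ be an embedded closed surface covered by $\Pi\times\{p\}$, for a totally geodesic plane $\Pi\subset\Hy^n$ and a point $p\in \Hy^m$. Let $C_0\subset S$ be a compact connected subsurface with geodesic boundary, and let $F=\pi_1(C_0)$.

Then there is a convex piece $M_0$ of dimension $n+m+1$ with $\pi_1(M_0)\cong\Gamma*_F\Gamma$. Its boundary consists of two copies of $B$ and a third component with fundamental group $\Gamma*_F\Gamma$.
\end{theorem}

The difficulty comes from higher rank. Each geodesic in $C_0$ lies in flats of $B$ and also bounds a flat strip in the handle, so the thickening has to keep many flat directions. Yet some strict convexity is needed to attach a handle along a small part of the boundary. We reconcile these demands by treating the two factors differently. The normal direction is curved against the second factor everywhere. It is curved against the first factor only in a thin layer along the boundary, and over $C_0$ this layer is pushed out of the manifold. The curvature computations extend those of Bishop--O'Neill \cite{BO} for warped products. For other smoothing constructions on products of hyperbolic spaces, concerning branched covers and complements of codimension $2$ submanifolds, see \cite{FS,CLMM}.

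To pass from a convex piece to a closed manifold we use Ontaneda's Riemannian hyperbolization \cite{On} in place of the reflection group trick. The following is a short consequence of his work.

\begin{theorem}[Closing up]\label{closing}
Let $M_0$ be a convex piece. Suppose that each component $\Sigma$ of $\partial M_0$ bounds a compact manifold and has $\Wh(\pi_1\Sigma)=0$. Then $M_0$ embeds, isometrically and $\pi_1$-injectively, in a closed nonpositively curved manifold of the same dimension.
\end{theorem}

\medskip
\textbf{Orbifolds.} Selberg's lemma says that a finitely generated linear group in characteristic $0$ is virtually torsion-free. Answering a question of Margulis, Kapovich \cite{Ka} showed that this fails for finitely generated discrete groups of isometries of Hadamard manifolds. His groups are not cocompact. We show that it fails for cocompact groups too.

\begin{theorem}[Failure of Selberg's lemma]\label{orbifold}
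There is a closed Riemannian orbifold of nonpositive sectional curvature that is not finitely covered by a manifold. Its fundamental group acts properly and cocompactly on a Hadamard manifold and is not virtually torsion-free.
\end{theorem}

The arithmetic input here is a theorem of Raghunathan \cite{Ra}, which Toledo \cite{To} used to construct projective varieties whose groups are not residually finite.

In Section~\ref{sec:arith} we choose $B$ and $C_0$. Theorem~\ref{gluing} is proved in Section~\ref{sec:gluing} and Theorem~\ref{closing} in Section~\ref{sec:closing}. We deduce Theorem~\ref{main} in Section~\ref{sec:main} and prove Theorem~\ref{orbifold} in Section~\ref{sec:orbifold}. An appendix contains the curvature formulas for twisted products.

Throughout, metrics are $C^\infty$, and \emph{nonpositively curved} refers to sectional curvature.

\section{The locally symmetric piece}\label{sec:arith}

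Let $k$ be a totally real cubic field, with real embeddings $\sigma_1,\sigma_2,\sigma_3$. Choose $\alpha,\beta\in k^*$ such that $\alpha$ is negative only at $\sigma_1$ and $\beta$ is negative only at $\sigma_2$. Put
\[q_0=x_1^2+x_2^2+\alpha x_3^2,\qquad q=q_0+\beta x_4^2+x_5^2,\]
and let $\mathbf H=\Spin(q_0)<\mathbf G=\Spin(q)$. The form $q$ has signature $(4,1)$ at $\sigma_1$ and $\sigma_2$ and is definite at $\sigma_3$. So arithmetic subgroups of $\mathbf G(k)$ act properly and cocompactly on $X=\Hy^4\times\Hy^4$. The form $q_0$ has signature $(2,1)$ at $\sigma_1$ and is definite at the other two places. So arithmetic subgroups of $\mathbf H(k)$ act cocompactly on a plane $\Pi$ in the first factor, and they fix the point $p=[e_4]$ in the second.

We need two known results.

\begin{theorem}[Congruence subgroup property]\label{csp}
Let $q$ be a nondegenerate quadratic form in at least five variables over a number field, and suppose that the ranks of $\Spin(q)$ at the archimedean places add up to at least $2$. Then the congruence kernel of $\Spin(q)$ is finite.
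\end{theorem}

This is due to Kneser \cite{Kn} for at least eight variables, and to Rapinchuk and Tomanov in general; see \cite[\S9.5]{PR} and \cite{PrR}.

\begin{theorem}[Strong approximation \cite{No,We}]\label{sa}
Let $\mathbf L$ be a connected, simply connected, semisimple $\Q$-group. A finitely generated Zariski dense subgroup of an arithmetic subgroup of $\mathbf L(\Q)$ has open closure in the group of finite adelic points of $\mathbf L$.
\end{theorem}

Let $r_4,r_5$ be the reflections in $e_4,e_5$. They act on $\mathbf G$ and on $X$, and their common fixed set in $X$ is $\Pi\times\{p\}$. Choose a torsion-free arithmetic subgroup $\Gamma<\mathbf G(k)$ such that
\begin{itemize}
\item[a)] every finite index subgroup of $\Gamma$ is open in the congruence topology of $\Gamma$;
\item[b)] $\Gamma$ preserves $\mathcal O_k^5$ and acts trivially on it modulo $3$;
\item[c)] $\Gamma$ has even index in some torsion-free arithmetic group;
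\item[d)] $\Gamma$ is invariant under $r_4$ and $r_5$.
\end{itemize}
For (a), use Theorem~\ref{csp} and take an open subgroup of the profinite completion that meets the congruence kernel trivially. For (c), pass to a deep congruence subgroup of $2$-power level. Properties (a)--(c) are inherited by finite index subgroups, so (d) is arranged by intersecting four conjugates.

Put $B=\Gamma\bs X$ and $\Lambda=\Gamma\cap\mathbf H(k)$. By (c), $B$ is an even degree cover of a closed manifold. So its Stiefel--Whitney numbers vanish, and $B$ bounds.

\begin{lemma}
The closed orientable surface $S=\Lambda\bs(\Pi\times\{p\})$ embeds in $B$.
\end{lemma}

\begin{proof}
Suppose that $\gamma\in\Gamma$ and that $x$ and $\gamma x$ both lie in $\Pi\times\{p\}$. For $i=4,5$, the element $\gamma^{-1}r_i\gamma r_i$ belongs to $\Gamma$ and fixes $x$, so it is trivial. Hence $\gamma e_i=\pm e_i$, and the sign is $+$ by (b). Thus $\gamma\in\Lambda$.
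\end{proof}

Let $C_0\subset S$ be a one-holed torus cut off by a separating simple closed geodesic, and let $F=\pi_1(C_0)<\Lambda$.

\begin{lemma}\label{nonsep}
There is $g\in\Gamma\smallsetminus F$ such that $g\in \Delta F$ for every finite index normal subgroup $\Delta$ of $\Gamma$.
\end{lemma}

\begin{proof}
Let $\mathbf L$ be the restriction of scalars of $\mathbf H$ from $k$ to $\Q$. Over $\mathbb C$ it is $\SL_2^3$, with factors indexed by the $\sigma_i$. We claim that $F$ is Zariski dense in $\mathbf L$.

The identity component $\mathbf L'$ of the Zariski closure of $F$ is defined over $\Q$. It maps onto the first factor because $F$ is a nonelementary Fuchsian group, and so it maps onto each factor by Galois conjugation. If $\mathbf L'\neq\mathbf L$, then two of its three projections are conjugate, by Goursat's lemma. So there are $i\ne j$ with $\sigma_i(\tr\gamma)=\sigma_j(\tr\gamma)$ for all $\gamma\in F\cap\mathbf L'$. As $k$ is cubic, these traces are rational. They therefore equal their images under $\sigma_2$, which lie in $[-2,2]$. This is impossible, since $F\cap \mathbf L'$ contains hyperbolic elements.

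By Theorem~\ref{sa}, the closure of $F$ in the congruence topology contains a finite index subgroup of $\Lambda$. Since $F$ has infinite index in $\Lambda$, this closure contains some $g\in\Lambda\smallsetminus F$. Now apply (a).
\end{proof}

\section{Gluing along a convex subsurface}\label{sec:gluing}

In this section we prove Theorem~\ref{gluing}. We thicken $B$, tilt the boundary of the thickening, cut off a small cap over $C_0$, attach a neck in its place, and double. Three small parameters $\eta,\eps,\delta$ are chosen in this order. The letter $\kappa$ denotes various positive constants, each independent of the parameter being chosen.

\subsection{Notation}
Write $H=\Hy^n$, with metric $g_H$. Let $Y=\Hy^{m+1}=\Hy^m\times\R$, with metric $g_Y=\cosh^2t\;g_{\Hy^m}+dt^2$. The group $\Gamma$ acts on $H\times Y$, preserving $t$, with quotient $B\times\R$. The function $\ell=\sinh t$ satisfies
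\[\Hess_Y\ell=\ell\,g_Y.\]
Vectors tangent to $Y$ are denoted by $A$, and vectors tangent to $H$ by $V$.

Let $C\subset\Pi$ be the convex set with $C_0=F\bs(C\times\{p\})$. Each boundary geodesic of $C$ lies in a hyperplane of $H$ orthogonal to $\Pi$. Let $h_j$ be the hyperbolic sine of the signed distance to the $j$-th such hyperplane, taken to be negative on the interior of $C$. The half-spaces $\{h_j\geq0\}$ are disjoint and locally finite. Fix a smooth convex function $\nu\colon\R\to[0,\infty)$ that vanishes exactly on $(-\infty,0]$, and put
\[s=\sinh^2 d(\,\cdot\,,\Pi)+\sum_j\nu(h_j).\]
We have $\Hess h_j=h_j\,g_H$, and the first term is a sum of squares of functions with the same property. So $s$ is a smooth convex $F$-invariant function on $H$. It vanishes exactly on $C$ and is proper on $F\bs H$.

For $a>0$, let $U(a)\subset F\bs(H\times\Hy^m)$ be the set where $s<a$ and the distance to $p$ in the second factor is less than $a$. These sets form a neighborhood basis of $C_0$. Since $C_0$ embeds in $B$, we can fix $a$ so that $U(4a)$ embeds in $B$, and we regard it as a subset of $B$. Choose smooth functions $\chi\colon B\to[0,1]$ and $\sigma\colon B\to[0,\infty)$ such that
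\begin{itemize}
\item[a)] $\chi$ has compact support in $U(4a)$ and equals $1$ on $U(3a)$;
\item[b)] $\sigma=s$ on a neighborhood of the support of $\chi$.
\end{itemize}

\subsection{The thickening}
On the part of $B\times\R$ where $-2<\ell<1+\eta$, put
\[\tau=\ell-1+\eta-2\eta\chi,\qquad f=1+\nu(\tau),\qquad g=g_Y+f^2g_H.\]
Note that $\tau<2\eta$, and that $f=1$ over $U(3a)$.

\begin{lemma}\label{thick}
If $\eta$ is small, then $g$ is nonpositively curved.
\end{lemma}

\begin{proof}
On the open set $\{\tau<0\}$ the metric is the product metric, and this set is dense in $\{\tau\le0\}$. So assume that $\tau>0$. Then $\ell>1-\eta$, and for small $\eta$ we get
\[\Hess_Y\tau=\ell\,g_Y-2\eta\Hess_Y\chi\ \ge\ \tfrac12 g_Y.\]
Hence
\begin{equation}\label{hessf}
\Hess_Yf(A,A)\ \ge\ \nu''\,(A\tau)^2+\tfrac12\nu'\,|A|^2,
\end{equation}
where $\nu'$ and $\nu''$ are evaluated at $\tau$. Let $u=\log f$, and let $d_H$ be the differential along $H$. Then
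\[d_H(Au)=\Big(\frac{\nu''}{f}-\frac{\nu'^2}{f^2}\Big)(A\tau)\,d_H\tau+\frac{\nu'}{f}\,d_H(A\tau).\]
We have $|d_H\tau|\le\kappa\eta$ and $|d_H(A\tau)|\le\kappa\eta|A|$, and $\nu',\nu''$ are bounded. Therefore $|d_H(Au)|\le\kappa\eta\,(\nu''|A\tau|+\nu'|A|)$, and \eqref{hessf} gives
\[|d_H(Au)|^2\le\kappa\eta^2\Hess_Yf(A,A).\]
As $\eta\to0$, the restriction of $f$ to each slice $H\times\{y\}$ tends to $1$ in the $C^2$ norm, uniformly in $y$. So we may assume that $f\le 2$ and that the slices have sectional curvature at most $-\frac12$.

Let $\omega$ be a decomposable bivector, split as in Lemma~\ref{twisted} of the appendix, and put $I=\sum_i\Hess_Yf(A_i,A_i)\geq0$. That lemma gives
\[\cR(\omega)\le-\tfrac12 I-\tfrac12|\omega_H|^2+\kappa\eta\sqrt I\,|\omega_H|.\]
This is nonpositive for small $\eta$.
\end{proof}

\subsection{Tilting the boundary}
Fix $\eta$. Put $\Psi=\ell+\eps\sigma$ and
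\[\Omega=\{\ell\ge-1,\ \Psi\le1\}\subset B\times\R.\]
Both boundary components of $\Omega$ are graphs over $B$. We call $\{\Psi=1\}$ the \emph{upper} one.

\begin{lemma}\label{tilt}
If $\eps$ is small, then $\Omega$ has convex boundary.
\end{lemma}

\begin{proof}
Near $\{\ell=-1\}$ the metric is the product metric and $-\ell$ is convex. For small $\eps$, the upper boundary lies in the region $1-\eta/2\le\ell\le1$. We show that $\Psi$ is convex there.

We use the connection \eqref{connection}. Since $\chi$ does not depend on $t$, we have $\langle\nabla u,\nabla\ell\rangle=\nu'\cosh^2t/f$. So
\begin{equation}\label{hessl}
\Hess\ell(A+V,A+V)=\ell\,|A|^2+\langle\nabla u,\nabla\ell\rangle|V|^2\ \ge\ \tfrac12\big(|A|^2+\nu'|V|^2\big).
\end{equation}
Where $\chi=0$ we have $\nu'\ge\nu'(\eta/2)>0$. There $\Hess\ell$ is uniformly positive definite, so $\Psi$ is convex for small $\eps$.

Near the support of $\chi$ we have $\sigma=s$, which is a convex function on $H$. Since $|du|\le\kappa\nu'$,
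\begin{align*}
\Hess s(A+V,A+V)&=\Hess_Hs(V,V)-2(Au+Vu)(Vs)+\langle\nabla u,\nabla s\rangle|V|^2\\
&\ge-\kappa\big(|A|^2+\nu'|V|^2\big).
\end{align*}
Together with \eqref{hessl}, this shows that $\Psi$ is convex there too, for small $\eps$.
\end{proof}

\subsection{Cutting off a cap}
Put $b=1-\eps a$ and $b'=\sqrt{1+b^2}$; we assume $b\ge\frac34$. Let $P\subset Y$ be the hyperplane orthogonal to the geodesic $\{p\}\times\R$ at the point where $\ell=b$. It is invariant under $F$. Take Fermi coordinates $(w,\theta)\in P\times\R$ on $Y$, with $\theta$ increasing along this geodesic. Let $v(w)$ be the hyperbolic cosine of the distance from $w$ to the point $P\cap(\{p\}\times\R)$. The hyperboloid model shows that
\[g_Y=d\theta^2+\cosh^2\theta\;g_P,\qquad \ell=b\,v\cosh\theta+b'\sinh\theta,\qquad \Hess_Pv=v\,g_P.\]
Put $Z=F\bs(H\times P)$, and define the \emph{cap}
\[K=\{\theta\ge-\delta,\ \ \ell+\eps s\le1\}\subset Z\times\R=F\bs(H\times Y).\]
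On $K$ we have
\[b\,v\le1+b'\sinh\delta,\qquad \sinh\theta\le\eps a,\qquad \eps s\le\eps a+b'\sinh\delta.\]
So $K$ is compact, and it lies over $U(3a)$ if $\eps$ is small and $\delta$ is small compared with $\eps$. Over $U(3a)$ the metric $g$ is the product metric and $\Psi=\ell+\eps s$. Thus $K$ is a subset of $\Omega$, and its frontier in $\Omega$ is the slice $Q=K\cap\{\theta=-\delta\}$. Let $\Omega'$ be the closure of $\Omega\smallsetminus K$.

\subsection{The neck}
We attach to $\Omega'$, along $Q$, a neck made of two parts. The first part makes the metric a product in $\theta$. The second part turns the boundary until it is parallel to $\partial_\theta$.

For the first part, choose a smooth convex function $E$ on $[-\delta,0]$ that equals $\cosh\theta$ near $-\delta$ and is constant near $0$. Let $J$ be the solution of $J''=E''\tanh\theta$ that equals $\sinh\theta$ near $-\delta$. Then $J$ is affine near $0$, and $E-1$, $E'$, $J$ and $J'-1$ are all $O(\delta)$. On $Z\times[-\delta,0]$ take the metric
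\[g_H+d\theta^2+E^2g_P.\]
It is nonpositively curved by Lemma~\ref{twisted}(ii). For this metric, the function $\hat\ell=b\,vE+b'J$ has Hessian
\[E''\,(bv+b'\tanh\theta)\,d\theta^2+E\,\big(bv(1+E'^2)+b'E'J'\big)\,g_P,\]
which is positive semidefinite for small $\delta$. So $\hat\ell+\eps s$ is convex. Its minimum on each slice $Z\times\{\theta\}$ is $b+O(\delta)$, which is less than $1$ for small $\delta$. The first part of the neck is the set $\{\hat\ell+\eps s\le1\}$. It is compact, and its lateral boundary is smooth and convex. Near $\theta=-\delta$ the metric and the defining function are those of $\Omega$, so this set attaches smoothly to $\Omega'$.

Near $\theta=0$ the metric is a product $g_Z+d\theta^2$, with $g_Z$ nonpositively curved. There the neck has the form $\{\Phi(z)\le1-c\theta\}$, where $c>0$ and $\Phi$ is a smooth proper convex function on $Z$ with $\min\Phi<1$. The next lemma supplies the second part.

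\begin{lemma}\label{neck}
Let $R\colon[0,1]\to(\min\Phi,1]$ be a smooth function that equals $1-c\theta$ near $0$ and is constant near $1$. There is a nonpositively curved metric on $Z\times[0,1]$, equal to $g_Z+d\theta^2$ near both ends, for which $\{\Phi(z)\le R(\theta)\}$ has convex lateral boundary.
\end{lemma}

\begin{proof}
Let $G=\Phi-R$. The gradient of a convex function vanishes only at its minima, so $|\nabla\Phi|$ has a positive lower bound on the compact set $\{G=0\}$. Hence there is a smooth function $\lambda(\theta)\ge0$, vanishing near $0$ and $1$, such that $\lambda|\nabla\Phi|^2\ge R''$ on $\{G=0\}$. Take the metric
\[g_Z+e^{2\lambda G}\,d\theta^2.\]
For each $\theta$, the function $e^{\lambda G}$ is convex on $Z$. So this metric is nonpositively curved by Lemma~\ref{twisted}(i).

Let $\xi+\zeta\partial_\theta$ be tangent to $\{G=0\}$, with $\xi$ tangent to $Z$, so that $d\Phi(\xi)=\zeta R'$. Along this hypersurface $\lambda G=0$ and $d(\lambda G)=\lambda\,dG$. By \eqref{connection}, the value of $\Hess G$ on this vector is
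\begin{multline*}
\Hess_Z\Phi(\xi,\xi)+2\zeta\lambda R'\,d\Phi(\xi)+\zeta^2\big(\lambda|\nabla\Phi|^2-\lambda R'^2-R''\big)\\
=\Hess_Z\Phi(\xi,\xi)+\zeta^2\big(\lambda|\nabla\Phi|^2+\lambda R'^2-R''\big),
\end{multline*}
which is nonnegative.
\end{proof}

\subsection{The double}
\begin{proof}[Proof of Theorem \ref{gluing}]
Let $M_1$ be the union of $\Omega'$ and the two parts of the neck. Near the face $\theta=1$ it is the Riemannian product of $\{\Phi\le R(1)\}$ with an interval. So the double $M_0$ of $M_1$ along this face is a smooth compact Riemannian manifold with smooth convex boundary. All the metrics above are defined and nonpositively curved on neighborhoods of the corresponding parts, and they agree near the interfaces. Hence $M_0$ is a convex piece.

It remains to find the fundamental groups. Each slice of the neck is a regular sublevel set in $Z$ of a function $a_1v+\eps s$, with $a_1>0$ depending smoothly on $\theta$. So the neck is diffeomorphic to the product of $Q$ with an interval. Such a function is proper and convex, and its critical set is a copy of $C_0$. Thus $\pi_1(Q)=F$, and $\partial Q$ is homotopy equivalent to $Z\smallsetminus C_0$. As $C_0$ has codimension $n+m-2\ge3$ in $Z$, the manifold $\partial Q$ is connected and $\pi_1(\partial Q)=F$.

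For small $\delta$ we have $\partial_\theta\ell>0$ on the region where $\theta\ge-\delta$ and $bv\le1+b'\sinh\delta$. So $K$ is the region between $Q$ and the graph of a function on $Q$, and this graph meets $Q$ exactly in $\partial Q$. It follows that $\Omega$ deformation retracts to $\Omega'$. Hence $\pi_1(M_1)=\Gamma$, and $\pi_1(M_0)=\Gamma*_F\Gamma$ by van Kampen's theorem.

Finally, let $\Sigma'$ be the part of the upper boundary of $\Omega$ that lies in $\Omega'$. Then $B\cong\Sigma'\cup_{\partial Q}Q$. Since $\pi_1(\partial Q)\to\pi_1(Q)$ is an isomorphism, $\pi_1(\Sigma')=\Gamma$. Apart from the two copies of $\{\ell=-1\}\cong B$, the boundary of $M_0$ consists of two copies of $\Sigma'$ joined by $\partial Q\times[0,1]$. The fundamental group of this component is $\Gamma*_F\Gamma$.
\end{proof}

\section{Closing up a convex piece}\label{sec:closing}

We use Riemannian hyperbolization in the following relative form.

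\begin{theorem}[Ontaneda \cite{On}]\label{ontaneda}
Let $\Sigma$ be a closed connected smooth manifold that bounds a compact manifold and has $\Wh(\pi_1\Sigma)=0$. Let $h$ be a Riemannian metric on $\Sigma$, and let $t_0\in\R$. Then there are $t_1>t_0$ and a compact Riemannian manifold $W$ of negative sectional curvature with $\partial W=\Sigma$, in which a collar of the boundary is isometric to
\[\big(\Sigma\times[t_1,t_1+1],\ dt^2+e^{2t}h\big),\qquad \partial W=\Sigma\times\{t_1\}.\]
\end{theorem}

This is what the proof of Theorem A in \cite{On} establishes before the cusp is inserted. One cones off the boundary of a filling of $\Sigma$ and hyperbolizes, and at a large distance from the cone point the metric is made a warped product over the prescribed metric $h$. At such distances the warping functions $2\sinh t$ and $e^t$ are interchangeable. The result is applied in this generality in \cite{Be}.

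\begin{proof}[Proof of Theorem \ref{closing}]
Let $\Sigma$ be a boundary component. An outer collar of $\Sigma$ in the ambient manifold has the form $\Sigma\times[0,r_1]$, with metric $g=dr^2+g_r$. Since $\Sigma$ is convex and the curvature is nonpositive, the Riccati equation shows that $r$ is convex on this collar.

Put $x=r_1-r$. Choose a smooth convex function $\varphi$ on $(-\infty,r_1)$ that vanishes on $(-\infty,0]$ and equals $-\log x$ near $r_1$. We regard $\varphi(r)$ as a convex function on the collar, extended by zero over $M_0$. Consider a plane with $g$-orthonormal basis $e_1,e_2$. Its curvatures $\sec$ for $g$ and $\widehat{\sec}$ for $e^{2\varphi}g$ are related by
\[e^{2\varphi}\,\widehat{\sec}=\sec-\sum_{i=1}^2\Hess\varphi(e_i,e_i)-\Big(|d\varphi|^2-\sum_{i=1}^2d\varphi(e_i)^2\Big).\]
So $e^{2\varphi}g$ is nonpositively curved. Where $\varphi=-\log x$, the formula reads
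\begin{equation}\label{conf}
\widehat{\sec}=-1-x\sum_{i=1}^2\Hess r(e_i,e_i)+x^2\sec.
\end{equation}

Let $h=g_{r_1}$, and let $\psi$ be a smooth function with values in $[0,1]$ that vanishes near $0$ and equals $1$ on $[1,\infty)$. For small $\mu>0$, replace $g_r$ by
\[h+\psi(x/\mu)\,(g_r-h).\]
Since $g_r-h=O(x)$, the new $g$ satisfies $\Hess r=O(1)$ and $\sec=O(1/\mu)$ on $\{x\le\mu\}$. So \eqref{conf} gives $\widehat{\sec}=-1+O(\mu)$ there.

We have extended the metric of $M_0$ to a nonpositively curved metric on an end $\Sigma\times[0,r_1)$. For large $t=-\log x$ this metric equals $dt^2+e^{2t}h$. Truncate the end and attach the manifold $W$ of Theorem~\ref{ontaneda}. Doing this for each boundary component gives a closed nonpositively curved manifold $M\supset M_0$.

Since $M_0$ has convex boundary, each nontrivial element of $\pi_1(M_0)$ is represented by a nonconstant loop that is a geodesic of $M$. Such a loop is not null-homotopic in $M$. So $\pi_1(M_0)$ injects.
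\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

Let $B$, $C_0$ and $F$ be as in Section~\ref{sec:arith}. Theorem~\ref{gluing} gives a $9$-dimensional convex piece $M_0$ with fundamental group $D=\Gamma*_F\Gamma$.

\begin{lemma}\label{notrf}
The group $D$ is not residually finite.
\end{lemma}

\begin{proof}
Let $i_1,i_2\colon\Gamma\to D$ be the two inclusions, and let $g$ be as in Lemma~\ref{nonsep}. Since $g\notin F$, the normal form theorem for amalgams gives $i_1(g)\ne i_2(g)$.

Let $\phi$ be a homomorphism from $D$ to a finite group, and put $\Delta=\ker(\phi i_1)\cap\ker(\phi i_2)$. By Lemma~\ref{nonsep} there is $\gamma\in F$ with $g\in\Delta\gamma$. Then
\[\phi i_1(g)=\phi i_1(\gamma)=\phi i_2(\gamma)=\phi i_2(g).\]
So the nontrivial element $i_1(g)\,i_2(g)^{-1}$ dies in every finite quotient of $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $T$ be a flat torus of dimension $d-9$. Then $M_0\times T$ is a convex piece of dimension $d$. We check the hypotheses of Theorem~\ref{closing}.

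The manifold $B$ bounds, and the third component of $\partial M_0$ is cobordant to $B\sqcup B$. So each component of $\partial(M_0\times T)$ bounds. The fundamental groups of these components are $\Gamma\times\mathbb Z^{d-9}$ and $D\times\mathbb Z^{d-9}$. These groups are torsion-free, and they act properly and cocompactly on the universal covers of $B\times T$ and $M_0\times T$, which are finite dimensional $\CAT(0)$ spaces. So their Whitehead groups vanish, by Bartels--L\"uck \cite{BL}.

Theorem~\ref{closing} gives a closed nonpositively curved $d$-manifold $M$ whose fundamental group contains $D$. Subgroups of residually finite groups are residually finite, so Lemma~\ref{notrf} completes the proof.
\end{proof}

The manifolds $M$ contain flats, so the construction says nothing about strictly negative curvature.

\medskip
\noindent\textbf{Question:} Is there a closed nonpositively curved Riemannian manifold, of positive dimension, with no nontrivial connected finite cover?

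\section{Orbifolds with no finite manifold cover}\label{sec:orbifold}

For $n\ge3$, let $\widetilde G$ be the universal cover of $G=\Spin(2,n)$, and let $z$ generate the infinite cyclic kernel of $\widetilde G\to G$.

\begin{theorem}[Raghunathan \cite{Ra}]\label{ragh}
For some $n\ge3$ there are a torsion-free cocompact lattice $\Gamma<G$ and an integer $j\ge1$ with the following property. Every finite index subgroup of the preimage $\widetilde\Gamma<\widetilde G$ contains $z^j$.
\end{theorem}

The symmetric space of $G$ is $\mathcal D=\widetilde G/\widetilde K$, where $\widetilde K=\Spin(n)\times\R$. It is irreducible and Hermitian; let $g_{\mathcal D}$ be an invariant metric. Choose a unitary character $\rho$ of $\widetilde K$ with $\rho(z)=e^{\pi i/j}$, and let $L\to\mathcal D$ be the associated line bundle with its invariant unitary connection. Let $r$ be the norm function on $L$.

We define a metric $g_\eps$ on $L$ as follows. The horizontal and vertical spaces are orthogonal. On horizontal spaces the metric is $\eps^{-1}\cosh^2r\;g_{\mathcal D}$. On the fibers it is the hyperbolic metric $dr^2+\sinh^2r\,d\theta^2$. This metric is invariant under $\widetilde G$ and under rotation of the fibers. Metrics of this kind over a negatively curved base go back to Anderson \cite{An}. The point here is that the curvature of $L$ vanishes on the flats of $\mathcal D$.

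\begin{lemma}\label{bundle}
If $\eps$ is small, then $g_\eps$ is nonpositively curved on $\{r\le2\}$.
\end{lemma}

\begin{proof}
By homogeneity it suffices to work along the fiber over the base point. Take normal coordinates for $\eps^{-1}g_{\mathcal D}$ and the radial trivialization of $L$. In these coordinates $g_\eps=g_0+O(\eps)$ in the $C^2$ norm on compact sets, where $g_0$ is the warped product $g_{\Hy^2}+\cosh^2r\;g_{\mathrm{Eucl}}$. For $g_0$, the curvature form $\cR$ (see the appendix) has no cross terms between horizontal, mixed and vertical bivectors. It equals $-|\cdot|^2$ on the mixed and on the vertical ones.

For $k\in\widetilde K$, the isometry $\rho(k)^{-1}k$ fixes our fiber pointwise and acts on the horizontal spaces by the isotropy representation. One such isometry acts on them by $-1$. So curvature components with an odd number of horizontal entries vanish. Let $\varpi$ be the K\"ahler form of the metric on the horizontal space. Every invariant $2$-form on that space is a multiple of $\varpi$. So for horizontal $\xi,\xi'$ and vertical $y,y'$, the component $\langle R(\xi,\xi')y,y'\rangle$ is $O(\eps)\,\varpi(\xi,\xi')\,|y\wedge y'|$.

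On $\mathcal D$, the curvature of $\xi\wedge\xi'$ is a negative multiple of $|[\xi,\xi']|^2$, and the K\"ahler form evaluated on $(\xi,\xi')$ is a linear function of the Lie bracket $[\xi,\xi']$. The level sets of $r$ are convex and are Riemannian submersions over rescaled copies of $\mathcal D$. So the Gauss equation and O'Neill's formula give
\[\cR(\xi\wedge\xi')\le-c\,\eps\,\varpi(\xi,\xi')^2\]
for $0<r\le2$, with $c>0$ independent of $\eps$. By continuity this also holds for $r=0$.

Now write $(\xi+y)\wedge(\xi'+y')=\xi\wedge\xi'+\omega_1+y\wedge y'$, with $\omega_1$ mixed. For small $\eps$, the value of $\cR$ on this bivector is at most
\[-c\,\eps\,\varpi(\xi,\xi')^2-\tfrac12|\omega_1|^2-\tfrac12|y\wedge y'|^2+\kappa\,\eps\,|\varpi(\xi,\xi')|\,|y\wedge y'|,\]
with $\kappa$ independent of $\eps$. This is nonpositive for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orbifold}]
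The group $\widetilde\Gamma/\langle z^{2j}\rangle$ acts effectively, properly and cocompactly on $\{r\le1\}\subset L$. The quotient $O_0$ is a nonpositively curved orbifold with convex boundary. Its singular set is the zero section, where the local group is cyclic of order $2j$ and is generated by $z$.

The boundary of $O_0$ is the manifold $\Sigma=\widetilde\Gamma\bs\widetilde G/\Spin(n)$. It is a circle bundle over $\Gamma\bs\mathcal D$, so it bounds. Its fundamental group $\widetilde\Gamma$ is a torsion-free cocompact lattice in a connected Lie group, so $\Wh(\pi_1\Sigma)=0$ by Bartels--Farrell--L\"uck \cite{BFL}. The construction in the proof of Theorem~\ref{closing} uses only an outer collar of $\Sigma$. It therefore embeds $O_0$ in a closed nonpositively curved orbifold $O$.

By \cite[Chapter III.$\mathcal G$]{BH}, the orbifold $O$ is the quotient of a Hadamard manifold by its orbifold fundamental group $\pi$, and the local groups inject into $\pi$. So the natural homomorphism $\widetilde\Gamma\to\pi$ sends $z^j$ to an element of order $2$. By Theorem~\ref{ragh}, this element lies in every finite index subgroup of $\pi$. Hence no finite index subgroup of $\pi$ is torsion-free, and no finite cover of $O$ is a manifold.
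\end{proof}

\section{Appendix: Twisted products}

Let $(Y,g_Y)$ and $(H,g_H)$ be any Riemannian manifolds, and let $f=e^u$ be a smooth positive function on $Y\times H$. The \emph{twisted product} metric is $g=g_Y+f^2g_H$. For vector fields $A,A'$ on $Y$ and $V,V'$ on $H$, the Koszul formula gives
\begin{equation}\label{connection}
\begin{gathered}
\nabla_AA'=\nabla^Y_AA',\qquad \nabla_AV=\nabla_VA=(Au)V,\\
\nabla_VV'=\nabla^H_VV'+(Vu)V'+(V'u)V-g(V,V')\nabla u.
\end{gathered}
\end{equation}
For any metric, let $\cR$ be the quadratic form on bivectors defined by the curvature tensor, with the sign for which $\cR(\xi\wedge\xi')=\sec(\xi,\xi')\,|\xi\wedge\xi'|^2$. Let $\cR_y$ be this form for the slice metric $f(y,\cdot)^2g_H$.

\begin{lemma}\label{twisted}
Let $E_i$ be a $g$-orthonormal basis tangent to $H$. Write a bivector as
\[\omega=\omega_Y+\sum_iA_i\wedge E_i+\omega_H,\]
with $\omega_Y$ and the $A_i$ tangent to $Y$ and $\omega_H$ tangent to $H$. Then
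\[\cR(\omega)\le\cR_Y(\omega_Y)-\frac1f\sum_i\Hess_Yf(A_i,A_i)+\cR_y(\omega_H)+c_0\,|\omega_H|\sum_i|d_H(A_iu)|,\]
where $c_0$ depends only on $\dim H$. If $\omega$ is decomposable, then so are $\omega_Y$ and $\omega_H$.

In particular, suppose that $Y$ is nonpositively curved and that $f$ is convex on each $Y\times\{\xi\}$. Then $g$ is nonpositively curved in each of the following cases:
\begin{itemize}
\item[(i)] $\dim H=1$;
\item[(ii)] $H$ is nonpositively curved and $f$ is a function on $Y$ alone.
\end{itemize}
\end{lemma}

\begin{proof}
The slices $Y\times\{\xi\}$ are totally geodesic. From \eqref{connection} we get
\begin{gather*}
R(A,A')V=0,\qquad R(A,V)A'=\frac{\Hess_Yf(A,A')}{f}\,V,\\
R(V,V')A=V(Au)\,V'-V'(Au)\,V.
\end{gather*}
The first identity shows that $\omega_Y$ has no cross terms with the other two components. The second gives the Hessian term. The third bounds the cross term between $\sum_iA_i\wedge E_i$ and $\omega_H$. The slices $\{y\}\times H$ are umbilic, so the Gauss equation gives
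\[\cR(\omega_H)=\cR_y(\omega_H)-|d_Yu|^2|\omega_H|^2.\]
This proves the inequality. If $\omega=(A+V)\wedge(A'+V')$, then $\omega_Y=A\wedge A'$ and $\omega_H=V\wedge V'$. In case (i) we have $\omega_H=0$, and in case (ii) we have $d_H(A_iu)=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} M. T. Anderson, \emph{Metrics of negative curvature on vector bundles}, Proc. Amer. Math. Soc. \textbf{99} (1987).

\bibitem{BFL} A. Bartels, F. T. Farrell and W. L\"uck, \emph{The Farrell--Jones conjecture for cocompact lattices in virtually connected Lie groups}, J. Amer. Math. Soc. \textbf{27} (2014).

\bibitem{BL} A. Bartels and W. L\"uck, \emph{The Borel conjecture for hyperbolic and $\CAT(0)$-groups}, Ann. of Math. \textbf{175} (2012).

\bibitem{Be} I. Belegradek, \emph{An assortment of negatively curved ends}, J. Topol. Anal. \textbf{5} (2013).

\bibitem{BO} R. L. Bishop and B. O'Neill, \emph{Manifolds of negative curvature}, Trans. Amer. Math. Soc. \textbf{145} (1969).

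\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BM} M. Burger and S. Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES \textbf{92} (2000).

\bibitem{CST} R. Canary, M. Stover and K. Tsouvkas, \emph{New nonlinear hyperbolic groups}, Bull. Lond. Math. Soc. \textbf{51} (2019).

\bibitem{CLMM} H. Cho, J.-F. Lafont, N. Miller and B. Minemyer, \emph{Codimension two complements in hyperbolic products}, arXiv:2611.30926.

\bibitem{DJL} M. Davis, T. Januszkiewicz and J.-F. Lafont, \emph{$4$-dimensional locally $\CAT(0)$-manifolds with no Riemannian smoothings}, Duke Math. J. \textbf{161} (2012).

\bibitem{FS} S. Fornari and V. Schroeder, \emph{Ramified coverings with nonpositive curvature}, Math. Z. \textbf{203} (1990).

\bibitem{Hu} B. Hu, \emph{Retractions of closed manifolds with nonpositive curvature}, in Geometric group theory (Columbus, 1992), de Gruyter, 1995.

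\bibitem{Ka} M. Kapovich, \emph{A note on Selberg's lemma and negatively curved Hadamard manifolds}, preprint, 2018.

\bibitem{Kn} M. Kneser, \emph{Normalteiler ganzzahliger Spingruppen}, J. Reine Angew. Math. \textbf{311/312} (1979).

\bibitem{LN} D. Long and G. Niblo, \emph{Subgroup separability and $3$-manifold groups}, Math. Z. \textbf{207} (1991).

\bibitem{Me} G. Mess, \emph{Examples of Poincar\'e duality groups}, Proc. Amer. Math. Soc. \textbf{110} (1990).

\bibitem{NP} T. T. Nguyen Phan, \emph{Gluing locally symmetric manifolds: asphericity and rigidity}, arXiv:1108.4127.

\bibitem{No} M. Nori, \emph{On subgroups of $\mathrm{GL}_n(\mathbb F_p)$}, Invent. Math. \textbf{88} (1987).

\bibitem{On} P. Ontaneda, \emph{Riemannian hyperbolization}, Publ. Math. IH\'ES \textbf{131} (2020).

\bibitem{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

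\bibitem{PrR} G. Prasad and A. Rapinchuk, \emph{Developments on the congruence subgroup problem after the work of Milnor, Bass and Serre}, in Collected papers of John Milnor V, Amer. Math. Soc., 2010.

\bibitem{Ra} M. S. Raghunathan, \emph{Torsion in cocompact lattices in coverings of $\Spin(2,n)$}, Math. Ann. \textbf{266} (1984); corrigendum, \textbf{303} (1995).

\bibitem{To} D. Toledo, \emph{Projective varieties with non-residually finite fundamental group}, Publ. Math. IH\'ES \textbf{77} (1993).

\bibitem{We} B. Weisfeiler, \emph{Strong approximation for Zariski-dense subgroups of semi-simple algebraic groups}, Ann. of Math. \textbf{120} (1984).

\bibitem{Wi} D. Wise, \emph{A non-Hopfian automatic group}, J. Algebra \textbf{180} (1996).

\end{thebibliography}

\end{document}
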